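\documentclass[reqno,a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ban}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
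\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Random environments in nilpotent groups]
{The quenched invariance principle for environments with constant drift in nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quenched invariance principle for random walks in stationary, ergodic and uniformly elliptic environments with constant drift, on every finitely generated nilpotent group. The limit is a hypoelliptic diffusion on a graded Lie group that depends on the drift. This extends Lawler's theorem on balanced walks in $\Z^d$, and it covers time-dependent environments and random acceleration models. The main step is an entropy bound for the invariant density of the environment seen from the particle. Its proof uses no maximum principle of Aleksandrov type.
\end{abstract}
\maketitle

\tableofcontents

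\section{Introduction}

A basic question on random walks in random environment is whether the walk, in almost every fixed environment, behaves at large scales like a diffusion with deterministic coefficients. Such a statement is called a \emph{quenched invariance principle}. For walks that are not reversible and environments that are merely ergodic, it is known only for a few classes of models.

One of these is the class of \emph{balanced} environments on $\Z^d$, where the mean displacement vanishes at every site. Lawler \cite{Law} proved that in a stationary, ergodic and uniformly elliptic balanced environment the rescaled walk converges to a Brownian motion. The analogous theorem for diffusions is due to Papanicolaou and Varadhan \cite{PV}. Guo and Zeitouni \cite{GZ} replaced uniform ellipticity by a moment condition, and Berger and Deuschel \cite{BD} removed ellipticity for i.i.d.\ environments. Deuschel, Guo and Ram\'irez \cite{DGR} treated environments that depend on time.

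Since the walk is a martingale, the difficulty lies in the law of large numbers for its quadratic variation. This follows once the environment seen from the particle has an invariant probability measure equivalent to the law of the environment \cite{PV,Koz}. There is no formula for such a measure. In the works above it is constructed by means of maximum principles of Aleksandrov--Bakelman--Pucci type, see also \cite{KT}, which rest on the convex geometry of $\R^d$.

Limit theorems on nilpotent groups have a separate history. For independent and identically distributed increments, the central limit theorem goes back to Cr\'epel and Raugi \cite{CR}. Alexopoulos \cite{Ale} obtained fine estimates for centered walks on discrete groups of polynomial growth. When the increments are not centered, the drift cannot simply be subtracted: it changes the scaling and the limit group. This case has been studied in depth by B\'enard and Breuillard \cite{BB}. Ishiwata, Kawabi and Namba \cite{IKN} proved an invariance principle for centered walks in \emph{periodic} environments, where the invariant measure is provided by the Perron--Frobenius theorem.

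It is natural to ask whether Lawler's theorem holds on nilpotent groups. We have found no answer in the literature, even for the discrete Heisenberg group. The classical proof does not carry over, because the generator controls second derivatives only in the horizontal directions. The same obstacle appears in the regularity theory of subelliptic equations in nondivergence form, see for instance \cite{AGT}. For kinetic equations in continuous variables, an Aleksandrov estimate has been obtained only recently \cite{LMM}.

In this paper we give a positive answer for every finitely generated nilpotent group and every ergodic law. We also allow the drift to be any constant, and we do not require the set of steps to be symmetric.

Let $\Gamma$ be an infinite, finitely generated nilpotent group, with identity $e$. By Mal'cev's theorem \cite[Chapter II]{Rag}, there is a homomorphism $x\mapsto\bar x$ with finite kernel from $\Gamma$ onto a cocompact lattice in a simply connected nilpotent Lie group. We identify this Lie group with its Lie algebra $\fn$ through the exponential map, and we denote by $\pi(x)$ the class of $\bar x$ in $\fn/[\fn,\fn]$. We fix a finite set $S$ that generates $\Gamma$ as a group, a number $\kappa>0$ and a vector $v\in\fn/[\fn,\fn]$, such that
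\[
\cP=\Big\{a\in[\kappa,1]^S:\ \sum_{s\in S}a_s=1,\quad \sum_{s\in S}a_s\,\pi(s)=v\Big\}
\]
is not empty. An \emph{environment with constant drift $v$} is an element $\omega=(\omega_s(x))_{x\in\Gamma,\,s\in S}$ of $\Omega=\cP^\Gamma$. The balanced case is $v=0$. Under the quenched law $P_\omega$, the walk $(Y_n)$ starts at $e$ and jumps from $x$ to $xs$ with probability $\omega_s(x)$.

The shifts of $\Omega$ are given by $(\tau_x\omega)(y)=\omega(xy)$. Throughout, $\PP$ is a probability measure on $\Omega$ that is invariant and ergodic under the shifts, and $\E$ is its expectation. The \emph{environment seen from the particle} is the Markov chain $(\tau_{Y_n}\omega)$ on $\Omega$.

\begin{theorem}[Invariant measure]\label{t:measure}
The environment seen from the particle has a unique invariant probability measure $\QQ=\rho\,\PP$ that is absolutely continuous with respect to $\PP$. This measure is ergodic and equivalent to $\PP$, and
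\begin{equation}\label{eq:mainentropy}
\E[\rho\log\rho]\le C,
\end{equation}
where $C$ depends only on $\Gamma$, $S$, $\kappa$ and $v$.
\end{theorem}

To describe the scaling limit we use a filtration adapted to the drift, in the spirit of \cite{CR,BB}. Choose a representative $\tilde v\in\fn$ of $v$. We give weight $2$ to $\tilde v$ and weight $1$ to all other elements of $\fn$. Let $\fn^j$ be the span of the iterated brackets, of any length $\ge1$, whose entries have total weight at least $j$. Then
\begin{equation}\label{eq:filtration}
\fn^1=\fn,\qquad \fn^2=[\fn,\fn]+\R\tilde v,\qquad [\fn^i,\fn^j]\subset\fn^{i+j},
\end{equation}
and $\fn^j=\{0\}$ for large $j$. We choose subspaces $V_j$ with $\fn^j=V_j\oplus\fn^{j+1}$, and we let $\delta_r$ act on $V_j$ as multiplication by $r^j$. This identifies the vector space $\fn$ with the graded Lie algebra $\bigoplus_j\fn^j/\fn^{j+1}$, and hence with the corresponding simply connected Lie group $\G$. When $v=0$, the group $\G$ is the Carnot group associated with $\Gamma$.

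For $s\in S$, let $X_s$ and $Z_s$ be the left invariant vector fields on $\G$ given by the components of $\bar s$ in $V_1$ and in $V_2$. We set
\[
D_s=\tfrac12X_s^2+Z_s,\qquad \cL_a=\sum_{s\in S}a_sD_s\quad\text{for }a\in\cP.
\]

\begin{theorem}[Quenched invariance principle]\label{t:QIP}
Let $\bar a\in\cP$ be given by $\bar a_s=\E[\rho\,\omega_s(e)]$. For $\PP$-a.e.\ $\omega$, the law under $P_\omega$ of
\[
\big(\delta_{1/\sqrt n}\,\overline{Y_{\lfloor nt\rfloor}}\big)_{t\ge0}
\]
converges weakly, in the Skorokhod topology, to the law of the diffusion on $\G$ with generator $\cL_{\bar a}$ started at the identity.

The same holds for the space-time walk $(Y_n,n)$, with $\fn$, $\bar s$ and $v$ replaced by $\fn\oplus\R$, $(\bar s,1)$ and $(v,1)$. In particular, $(\pi(Y_{\lfloor nt\rfloor})-ntv)/\sqrt n$ converges to a Brownian motion with covariance $\sum_s\bar a_s(\pi(s)-v)\otimes(\pi(s)-v)$.
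\end{theorem}

For $\Gamma=\Z^d$ and $v=0$ this is Lawler's theorem. Nonzero drifts allow one to treat time as a coordinate of the group, as we do in Section~\ref{s:appl}. We always assume uniform ellipticity, so our results do not contain the degenerate cases of \cite{GZ,BD,DGR}.

The proof of \eqref{eq:mainentropy} has three steps. We take an approximately invariant density $m$, regard it as a function on $\Gamma$, and mollify it at all dyadic scales by group convolution. First, the entropy of $m$ is bounded by the sum over the scales of its squared oscillations (Proposition~\ref{p:entropy}). Second, the squared oscillations of the \emph{coefficients} $\omega_s$, measured with the weight $m$, are summable whatever $m$ is (Proposition~\ref{p:square}). Third, the equation for $m$ bounds the first kind of oscillation by the second (Section~\ref{s:measure}). Only this last step uses the walk, and it requires only the fundamental solution of the constant coefficient operator $\cL_a$.

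Two ideas from analysis lie behind this scheme. The link between the entropy of a weight and a square sum of its oscillations is familiar from the work of Fefferman, Kenig and Pipher \cite{FKP} on $A_\infty$ weights. The idea of freezing the direction of a vector measure subject to a differential constraint, and then inverting the resulting operator, is due to De Philippis and Rindler \cite{DR}. It was used for higher integrability in \cite{ADHRS}, and it was extended to hypoelliptic operators on Carnot groups by De Philippis, Gervani, Massaccesi and Vittone \cite{DGMV}. Here we need a quantitative version that holds uniformly down to the scale of the lattice.

\section{Preliminaries}

This section collects the geometric facts that we need. The letter $C$ denotes positive constants that depend only on $\Gamma$, $S$, $\kappa$, $v$ and on the auxiliary choices made once and for all. Any further dependence is shown by a subscript or stated explicitly. We write $f\approx g$ if $C^{-1}g\le f\le Cg$, and we set $\D=\{1,2,4,\dots\}$.

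\subsection{Basic facts on the limit group}

We write $\xi^{(j)}$ for the component of $\xi\in\fn$ in $V_j$, and $\xi\cdot\eta$ for the Baker--Campbell--Hausdorff product of $\fn$. By \eqref{eq:filtration},
\begin{equation}\label{eq:BCH}
(\xi\cdot\eta)^{(j)}=\xi^{(j)}+\eta^{(j)}+P_j(\xi,\eta),
\end{equation}
where each monomial of the polynomial $P_j$ has weighted degree at most $j$ and involves both $\xi$ and $\eta$. Therefore the product
\[
\xi*_\ep\eta=\delta_\ep(\delta_{1/\ep}\xi\cdot\delta_{1/\ep}\eta)
\]
is a polynomial in $(\xi,\eta,\ep)$. Its value at $\ep=0$ is the product $\xi*\eta$ of $\G$. For all these products the one-parameter subgroups are the lines through the origin, and Lebesgue measure is a left and right Haar measure. The Jacobian of $\delta_r$ is $r^Q$, where $Q=\sum_jj\dim V_j$.

\begin{lemma}\label{l:hypo}
If $a\in\cP$, then $\sum_sa_s\bar s^{(1)}=0$. Moreover, $\cL_a$ and its transpose are hypoelliptic.
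\end{lemma}

\begin{proof}
The vector $\sum_sa_s\bar s$ belongs to $\tilde v+[\fn,\fn]\subset\fn^2$, which gives the first claim. It also shows that $Z=\sum_sa_sZ_s$ differs from $\tilde v^{(2)}$ by a sum of graded brackets of elements of $V_1$. By the definition of $\fn^j$, the graded Lie algebra is generated by $V_1$ and $\tilde v^{(2)}$. The fields $X_s$ span $V_1$, because $S$ generates $\Gamma$. Hence the $X_s$ and $Z$ generate the Lie algebra of $\G$, and H\"ormander's theorem \cite{Hor} applies to $\frac12\sum_sa_sX_s^2\pm Z$.
\end{proof}

We will combine this lemma with the following result.

\begin{theorem}[{Folland \cite[Theorem 2.1]{Fol}}]\label{t:Folland}
Suppose that $Q>2$. Let $\cL$ be a left invariant differential operator on $\G$, homogeneous of degree $2$, such that $\cL$ and its transpose are hypoelliptic. Then $\cL$ has a fundamental solution at the origin that is smooth away from the origin and homogeneous of degree $2-Q$.
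\end{theorem}

\begin{lemma}[Taylor expansion]\label{l:Taylor}
Let $F\in C^\infty(\G)$. As $\ep\to0$, uniformly for $a\in\cP$ and for $\xi$ in compact sets,
\begin{align*}
F(\xi*_\ep\delta_\ep\bar s)-F(\xi)&=\ep X_sF(\xi)+O(\ep^2),\\
\sum_sa_s\big(F(\xi*_\ep\delta_\ep\bar s)-F(\xi)\big)&=\ep^2\cL_aF(\xi)+O(\ep^3).
\end{align*}
\end{lemma}

\begin{proof}
Let $\eta^\ep$ be the vector field that is left invariant for $*_\ep$ and equals $\eta$ at the origin. It is linear in $\eta$ and polynomial in $\ep$, and its integral curves are $\theta\mapsto\xi*_\ep\theta\eta$. Taylor's formula along these curves gives
\[
F(\xi*_\ep\delta_\ep\bar s)-F(\xi)=\ep\,(\bar s^{(1)})^\ep F(\xi)+\ep^2D_sF(\xi)+O(\ep^3).
\]
When we average with the weights $a_s$, the first term vanishes by Lemma~\ref{l:hypo}.
\end{proof}

\subsection{Metric structure and mollifiers}

Given norms on the spaces $V_j$, we set $\|\xi\|=\max_j|\xi^{(j)}|^{1/j}$. Following Guivarc'h \cite{Gui}, we choose these norms inductively so that
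\[
|P_j(\xi,\eta)|\le\sum_{k,l\ge1,\ k+l\le j}\|\xi\|^k\|\eta\|^l.
\]
This is achieved by multiplying the norm of $V_j$ by a small factor, since $P_j$ depends only on components of weight less than $j$. By \eqref{eq:BCH}, and then by rescaling, we get
\[
\|\xi\cdot\eta\|\le\|\xi\|+\|\eta\|+1,\qquad \|\xi*\eta\|\le\|\xi\|+\|\eta\|.
\]
We put $|e|=0$ and $|x|=1+\|\bar x\|$ for $x\ne e$. Then $d(x,y)=|x^{-1}y|$ is a left invariant distance on $\Gamma$. Its closed balls are denoted by $B(x,r)$.

\begin{definition}[Discretization]
For $F\in C_c^\infty(\G)$ and $r\ge1$, we set
\[
F^{[r]}(x)=r^{-Q}F(\delta_{1/r}\bar x),\qquad x\in\Gamma.
\]
\end{definition}

We normalize Lebesgue measure so that the covolume of the lattice equals the order of the kernel of $x\mapsto\bar x$. Then
\begin{equation}\label{eq:Riemann}
\Big|\sum_{x\in\Gamma}F^{[r]}(x)-\int_\G F\Big|\le\frac{C_F}r.
\end{equation}
Indeed, tile $\fn$ by the left translates of a bounded fundamental domain. Only $O(r^Q)$ tiles meet the support of $F\circ\delta_{1/r}$. On each of them this function oscillates by $O(1/r)$, because $\delta_{1/r}(\bar x\cdot\eta)=\delta_{1/r}\bar x*_{1/r}\delta_{1/r}\eta$. Applying \eqref{eq:Riemann} to bump functions, we find that $\#B(x,r)\approx r^Q$ for $r\ge1$.

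\begin{definition}[Mollifiers]
For $r\ge1$ and $z\in\Gamma$, we set
\[
\phi_r(z)=\frac{c_r\,r}{(r+|z|)^{Q+1}},
\]
where $c_r\approx1$ is chosen so that $\sum_z\phi_r(z)=1$.
\end{definition}

The polynomial tail of $\phi_r$ will take the place of a doubling property for our densities. For $1\le r\le q$ we have
\begin{equation}\label{eq:scales}
\phi_q\le C\,\frac qr\,\phi_r\ \text{ on }\Gamma,\qquad \phi_r(z)\le C\,\frac rq\,\phi_q(z)\ \text{ if }|z|\ge q.
\end{equation}
If $r+|z|\approx r+|z'|$, then
\begin{equation}\label{eq:lip}
\phi_r(z')\approx\phi_r(z),\qquad |\phi_r(z')-\phi_r(z)|\le C\,\frac{\big||z'|-|z|\big|}{r+|z|}\,\phi_r(z).
\end{equation}
With the convolution $f\star g(z)=\sum_yf(y)g(y^{-1}z)$, we also have, for $1\le r\le q$,
\begin{equation}\label{eq:conv}
\phi_r\star\phi_q+\phi_q\star\phi_r\le C\phi_q,\qquad \sum_z|z|^{1/2}\phi_r(z)\le Cr^{1/2}.
\end{equation}
For the first inequality, if $|z|\le2q$ we bound $\phi_q$ by its maximum. If $|z|>2q$, one of $y$ and $y^{-1}z$ has length at least $|z|/2$, and the corresponding factor is at most $C\phi_q(z)$.

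\subsection{Test functions}

We measure oscillations by duality with a weighted H\"older class.

\begin{definition}
For $g:\Gamma\to\R$ and $r\ge1$, we denote by $\|g\|_r$ the least $M$ such that
\[
|g(z)|\le M\phi_r(z),\qquad |g(z')-g(z)|\le M\Big(\frac{d(z,z')}{r+|z|}\Big)^{1/2}\phi_r(z)
\]
for all $z,z'\in\Gamma$ with $d(z,z')\le(r+|z|)/2$.
\end{definition}

\begin{remark}\label{r:norm}
The following facts are immediate from the definition and from \eqref{eq:lip}.
\begin{enumerate}[(a)]
\item We have $|\sum_zg(z)|\le\|g\|_r$ and $\|\phi_r\|_r\le C$.
\item If $d(z,z')\ge(r+|z|)/10$, the second condition follows from the first, up to a constant factor. Moreover, for all $z,z'\in\Gamma$,
\[
|g(z')-g(z)|\le C\|g\|_r\min\{1,d(z,z')/r\}^{1/2}\big(\phi_r(z)+\phi_r(z')\big).
\]
\item Let $\chi:\Gamma\to[0,1]$ vanish outside a set $U\subset B(e,5r)$, and let $|\chi(z)-\chi(z')|\le C(d(z,z')/r)^{1/2}$ on $\Gamma$. Suppose that $|f(z)|\le M$ and $|f(z)-f(z')|\le M(d(z,z')/r)^{1/2}$ for $z,z'\in U$. Then $\|\chi f\|_r\le CMr^Q$.
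\end{enumerate}
\end{remark}

For $F\in C_c^\infty(\G)$, let $\|F\|_*$ be the least $M$ such that
\[
|F(\xi)|\le M(1+\|\xi\|)^{-Q-1},\qquad |XF(\xi)|\le M(1+\|\xi\|)^{-Q-1-j}
\]
for all $\xi$, all $j$ and all left invariant fields $X$ given by unit vectors of $V_j$.

\begin{lemma}\label{l:transfer}
If $F\in C_c^\infty(\G)$, then $\|F^{[r]}\|_r\le C\|F\|_*$ for all $r$ larger than some number depending on $F$.
\end{lemma}

\begin{proof}
The size condition is clear. Let $z\ne z'$ with $d(z,z')\le(r+|z|)/2$, and put $\xi=\delta_{1/r}\bar z$ and $\eta=\delta_{1/r}\overline{z^{-1}z'}$. Then $\|\eta\|\le(1+\|\xi\|)/2$. Integrating along $\theta\mapsto\xi*\theta\eta$, we get
\[
|F(\xi*\eta)-F(\xi)|\le C\|F\|_*\,\|\eta\|\,(1+\|\xi\|)^{-Q-2},
\]
which is a bound of the required form. It remains to compare $\xi*\eta$ with $\delta_{1/r}\bar z'=\xi*_{1/r}\eta$. We may assume that $z$ or $z'$ lies in the support of $F^{[r]}$, so that $\xi$ and $\eta$ lie in a compact set depending only on $F$. Since $d(z,z')\ge1$,
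\begin{equation}\label{eq:products}
|F(\xi*_{1/r}\eta)-F(\xi*\eta)|\le\frac{C_F}r\le\frac{C_F}{\sqrt r}\Big(\frac{d(z,z')}r\Big)^{1/2}.
\end{equation}
This term is negligible for large $r$.
\end{proof}

\subsection{Stationary fields}

To a random variable $f$ on $\Omega$ we associate the random function $f(x)=f\circ\tau_x$ on $\Gamma$. Thus $f=f(e)$ and $f(x)\circ\tau_z=f(zx)$. We write $\ban{f,g}=\sum_zf(z)g(z)$, and we define the mollification
\[
f_r=\ban{f,\phi_r},\qquad\text{so that}\qquad f_r(x)=\sum_z\phi_r(x^{-1}z)f(z).
\]
Let $M(x,y)$ be a random kernel with $M(x,y)\circ\tau_z=M(zx,zy)$. By stationarity, $\E M(e,y)=\E M(y^{-1},e)$. Hence
\begin{equation}\label{eq:transport}
\E\sum_yM(e,y)=\E\sum_xM(x,e)
\end{equation}
whenever $M\ge0$ or the sums converge absolutely in $L^1(\PP)$.

We will also use the mean ergodic theorem in the form
\begin{equation}\label{eq:ergodic}
f_r\to\E f\quad\text{in }L^2(\PP)\text{ as }r\to\infty,\qquad\text{for }f\in L^2(\PP).
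\end{equation}
For $f=h\circ\tau_s-h$ this follows from \eqref{eq:lip}. By ergodicity, such functions span a dense subspace of the functions with zero mean.

\section{Entropy and oscillation of stationary densities}

The two estimates of this section do not involve the walk. We fix a random variable $m$ with $\E m=1$ that is bounded above and below by positive constants. None of the estimates depends on these bounds. By \eqref{eq:scales} and \eqref{eq:lip},
\begin{equation}\label{eq:doubling}
m_q\le C\,\frac qr\,m_r\ \text{ if }r\le q,\qquad m_r(x)\approx m_r(y)\ \text{ if }d(x,y)\le5r.
\end{equation}

\subsection{Oscillation of the density}

\begin{definition}
The \emph{oscillation of $m$ at scale $r$} is the random variable
\[
O_r=\sup\Big\{|\ban{m,g}|:\ \|g\|_r\le1,\ \sum_zg(z)=0\Big\}.
\]
We also set $\cO(r)=\E[O_r^2/m_r]$.
\end{definition}

The supremum is measurable, because $m$ is bounded and $\ell^1(\Gamma)$ is separable. Clearly $O_r\le m_r$, so that $\cO(r)\le1$. For any $g$ with $\|g\|_r<\infty$, Remark~\ref{r:norm}(a) gives
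\begin{equation}\label{eq:nonzero}
\Big|\ban{m,g}-m_r\sum_zg(z)\Big|\le C\|g\|_r\,O_r.
\end{equation}

\begin{proposition}\label{p:entropy}
We have $\displaystyle\E[m\log m]\le C+C\sum_{r\in\D}\cO(r)$.
\end{proposition}

\begin{proof}
Fix $r\in\D$, and let $x,x'\in B(e,r)$ and $q\in\{r,2r\}$. We claim that
\begin{equation}\label{eq:holder}
|m_q(x)-m_r|\le CO_r,\qquad |m_q(x)-m_q(x')|\le C\Big(\frac{d(x,x')}r\Big)^{1/2}O_r.
\end{equation}
The first bound is \eqref{eq:nonzero} for the function $z\mapsto\phi_q(x^{-1}z)$. For the second, consider $g(z)=\phi_q(x^{-1}z)-\phi_q(x'^{-1}z)$, which has zero sum. By \eqref{eq:lip}, we have $|g|\le Cr^{-1}d(x,x')\phi_r$ and
\[
|g(z')-g(z)|\le C\min\Big\{\frac{d(x,x')}r,\frac{d(z,z')}{r+|z|}\Big\}\phi_r(z)
\]
when $d(z,z')\le(r+|z|)/2$. Bounding the minimum by the geometric mean, we obtain $\|g\|_r\le C(d(x,x')/r)^{1/2}$. This proves \eqref{eq:holder}.

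Now let $u=(m_r-m_{2r})/m_{2r}$, and let $\beta$ be the probability on $\Gamma$ proportional to $(1-|z|/r)^+$. On $B(e,r)$ we have $m_{2r}(x)\approx m_r\ge O_r$. Hence \eqref{eq:holder} and Remark~\ref{r:norm}(c) give
\[
\|\beta u\|_r\le CO_r/m_r.
\]
Since $\E[m_{2r}u]=\E m_r-\E m_{2r}=0$, stationarity yields
\begin{align*}
\E[mu]&=\E\sum_z\beta(z)u(z)\big(m(z)-m_{2r}(z)\big)\\
&=\E\sum_z\beta(z)u(z)\big(m(z)-m_r\big)+\E\sum_z\beta(z)u(z)\big(m_r-m_{2r}(z)\big).
\end{align*}
Each of the last two sums is at most $CO_r^2/m_r$, by \eqref{eq:nonzero} and by \eqref{eq:holder} respectively. As $\log(1+u)\le u$, we get
\[
\E\big[m\log(m_r/m_{2r})\big]\le C\cO(r).
\]
We sum over $r\in\D$. The claim follows, because $m\le Cm_1$ and because $\E[m\log m_r]\to0$ as $r\to\infty$, by \eqref{eq:ergodic}.
\end{proof}

\subsection{Oscillation of the coefficients}

We now average the environment with the weight $m$, by setting
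\[
a^r_s=\frac{\ban{m\,\omega_s,\phi_r}}{m_r},\qquad s\in S.
\]
The random vector $a^r$ belongs to $\cP$, since $\cP$ is closed and convex.

\begin{definition}
The \emph{oscillation of the coefficients at scale $r$} is
\[
A_r=\sum_{s\in S}\ \sup_{\|h\|_r\le1}\Big|\sum_zm(z)\big(\omega_s(z)-a^r_s\big)h(z)\Big|.
\]
We also set $\cA(r)=\E[A_r^2/m_r]$.
\end{definition}

The next estimate is proved by the classical method of almost orthogonality, see \cite[Chapter VII]{Ste}.

\begin{proposition}\label{p:square}
We have $\displaystyle\sum_{r\in\D}\cA(r)\le C$.
\end{proposition}

\begin{proof}
Fix $s\in S$. For each $r\in\D$, we choose measurably, from a countable dense set, a random function $h^r$ with $\|h^r\|_r\le1$ that attains at least half of the supremum corresponding to $s$. We put
\[
g^r=h^r-\frac{\ban{m,h^r}}{m_r}\,\phi_r.
\]
Then $\|g^r\|_r\le C$ and
\begin{equation}\label{eq:cancel}
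\ban{m,g^r}=0,\qquad \ban{m\,\omega_s,g^r}=\sum_zm(z)\big(\omega_s(z)-a_s^r\big)h^r(z).
\end{equation}
Let $k_r(x,z)=m_r(x)^{-1/2}\,(g^r(x^{-1}z)\circ\tau_x)$. We define a bounded operator $T_r:L^2(m\PP)\to L^2(\PP)$, whose adjoint is computed by \eqref{eq:transport}:
\[
T_rf=\sum_zk_r(e,z)m(z)f(z),\qquad T_r^*f=\sum_yk_r(y,e)f(y).
\]
By \eqref{eq:cancel}, it suffices to show that
\begin{equation}\label{eq:Bessel}
\sum_{r\in\D}\E\big[(T_rf)^2\big]\le C\,\E[mf^2],
\end{equation}
and then to take $f=\omega_s(e)$.

Let $r\le q$. We have $T_rT_q^*f=\sum_yM(e,y)f(y)$, where
\[
M(x,y)=\sum_zk_r(x,z)\,k_q(y,z)\,m(z).
\]
The size bounds for $g^r$ and $g^q$ give
\begin{equation}\label{eq:row}
\sum_y|M(x,y)|\,m_q(y)^{1/2}\le C\,m_r(x)^{1/2}.
\end{equation}
By the first identity in \eqref{eq:cancel}, we may replace $k_q(y,z)$ by $k_q(y,z)-k_q(y,x)$ in the definition of $M$. Set $\theta(x,z)=\min\{1,d(x,z)/q\}^{1/2}$. Then
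\[
\sum_x\phi_r(x^{-1}z)\,\theta(x,z)\big(\phi_q(y^{-1}z)+\phi_q(y^{-1}x)\big)\le C\Big(\frac rq\Big)^{1/2}\phi_q(y^{-1}z).
\]
For the terms with $d(x,z)\le q$, this follows from \eqref{eq:lip} and the second inequality in \eqref{eq:conv}. For the others, it follows from \eqref{eq:scales} and the first inequality in \eqref{eq:conv}. Using Remark~\ref{r:norm}(b), multiplying by $m(z)$ and summing over $z$, we obtain
\begin{equation}\label{eq:column}
\sum_x|M(x,y)|\,m_r(x)^{1/2}\le C\Big(\frac rq\Big)^{1/2}m_q(y)^{1/2}.
\end{equation}

Let $f,f'\in L^2(\PP)$. By the Cauchy--Schwarz inequality and \eqref{eq:transport}, the square of $\E[f'\,T_rT_q^*f]$ is at most
\[
\E\Big[f'^2\sum_y|M(e,y)|\frac{m_q(y)^{1/2}}{m_r(e)^{1/2}}\Big]\ \E\Big[f^2\sum_x|M(x,e)|\frac{m_r(x)^{1/2}}{m_q(e)^{1/2}}\Big].
\]
So \eqref{eq:row} and \eqref{eq:column} give $\|T_rT_q^*\|\le C(r/q)^{1/4}$. Expanding the square, we deduce that
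\[
\E\Big[m\Big(\sum_rT_r^*f^r\Big)^2\Big]\le C\sum_r\E\big[(f^r)^2\big]
\]
for every finite family $(f^r)_{r\in\D}$ in $L^2(\PP)$. This is the dual form of \eqref{eq:Bessel}.
\end{proof}

\section{The invariant measure}\label{s:measure}

In this section we prove Theorem~\ref{t:measure}. We may assume that $Q>2$. Otherwise we replace $\Gamma$ by $\Gamma\times\Z^3$ and $S$ by $S\times\{0,\pm e_1,\pm e_2,\pm e_3\}$, and at the site $(x,k)$ we give the step $(s,\sigma)$ the probability $\omega_s(x)/7$. The new law is ergodic and has drift $(v,0)$. The environment seen from the particle is the same Markov chain, and $Q$ is increased by $3$.

\subsection{Approximately invariant densities}

The transition operator of the environment seen from the particle and its adjoint with respect to $\PP$ are
\[
\Pi f=\sum_s\omega_s(e)f(s),\qquad \Pi^*f=\sum_s\omega_s(s^{-1})f(s^{-1}).
\]
For $0<\lambda\le1/2$ we define
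\[
m=m^\lambda=\lambda\sum_{k\ge0}(1-\lambda)^k\,(\Pi^*)^k1.
\]
The variable $(\Pi^*)^k1$ is the sum over $y\in\Gamma$ of the probabilities of going from $y$ to $e$ in $k$ steps. It is therefore at most $C(1+k)^Q$. Thus $m$ is bounded, $m\ge\lambda$ and $\E m=1$, so the previous section applies to $m$. Moreover,
\begin{equation}\label{eq:resolvent}
m=\lambda+(1-\lambda)\Pi^*m.
\end{equation}
Let $L_\omega f(x)=\sum_s\omega_s(x)(f(xs)-f(x))$. For every finitely supported $f:\Gamma\to\R$, equation \eqref{eq:resolvent} gives
\begin{equation}\label{eq:weak}
(1-\lambda)\ban{m,L_\omega f}=\lambda\ban{m-1,f}.
\end{equation}
For $F\in C_c^\infty(\G)$, Lemma~\ref{l:Taylor} gives
\begin{equation}\label{eq:consistency}
\Big|r^2L_\omega F^{[r]}-\sum_s\omega_s\,(D_sF)^{[r]}\Big|\le\frac{C_F}r\,\phi_r\qquad\text{on }\Gamma.
\end{equation}
The errors at scale $r$ will be measured by
\[
\theta_r=\frac1r+\min\Big\{\lambda r^2,\frac1{\lambda r^2}\Big\},\qquad\text{which satisfies}\qquad\sum_{r\in\D}\theta_r\le5.
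\]
All constants and thresholds below are deterministic and independent of $\lambda$ and $\PP$.

\subsection{Freezing the coefficients}

We first test $m$ against one smooth function with zero integral.

\begin{lemma}\label{l:freeze}
Let $F\in C_c^\infty(\G)$ with $\int F=0$, and let $\ep>0$. For every sufficiently large $R\in\D$ there are $r_0$ and $C_0$, depending on $F$, $\ep$ and $R$, such that for all $r\ge r_0$
\[
|\ban{m,F^{[r]}}|\le\ep\,O_r+\ep R^{-1/2}O_{Rr}+C_0A_r+C_0\,\theta_r(m_r+1).
\]
\end{lemma}

\begin{proof}
Suppose first that $\lambda r^2\ge1$. By \eqref{eq:weak}, \eqref{eq:consistency} and \eqref{eq:Riemann},
\[
|\ban{m,F^{[r]}}|\le\frac{C_F}r+\frac{C_F}{\lambda r^2}\,m_r,
\]
and we are done. So we assume that $\lambda r^2<1$.

For $b\in\cP$, let $\cE_b$ be the fundamental solution of $\cL_b$ given by Lemma~\ref{l:hypo} and Theorem~\ref{t:Folland}. The function
\[
f_b(\xi)=\int_\G F(\eta)\,\cE_b(\eta^{-1}*\xi)\,d\eta
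\]
is smooth and solves $\cL_bf_b=F$. Let $D$ be a left invariant differential operator, homogeneous of degree $k\ge0$. Then $D\cE_b$ is homogeneous of degree $2-Q-k$. By scaling,
\[
D\cE_b(\eta^{-1}*\xi)-D\cE_b(\xi)=O(\|\xi\|^{1-Q-k})
\]
for bounded $\eta$ and large $\xi$. Since $\int F=0$, it follows that
\begin{equation}\label{eq:decay}
|Df_b(\xi)|\le C_{F,b,D}\,(1+\|\xi\|)^{1-Q-k}.
\end{equation}

Fix a smooth function $\zeta$ that equals $1$ on $\{\|\xi\|\le1\}$ and vanishes outside $\{\|\xi\|\le2\}$. Let $R$ be so large that $F$ is supported in $\{\|\xi\|<R\}$. We set $f_{b,R}=(\zeta\circ\delta_{1/R})f_b$ and define $H_{b,R}$ by
\begin{equation}\label{eq:parametrix}
\cL_bf_{b,R}=F+R^{-Q-1}H_{b,R}\circ\delta_{1/R}.
\end{equation}
The function $H_{b,R}$ is supported in $\{1\le\|\xi\|\le2\}$. The functions $D_sf_{b,R}$ have zero integral, and hence so does $H_{b,R}$. By \eqref{eq:decay} and the Leibniz rule, there is $N_b<\infty$, \emph{independent of $R$}, such that
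\[
\|D_sf_{b,R}\|_*\le N_b\quad\text{for all }s\in S,\qquad \|H_{b,R}\|_*\le N_b.
\]
Let $\ep'>0$. By compactness, there is a finite set $\cP_0\subset\cP$ such that every $a\in\cP$ satisfies $N_b\sum_s|a_s-b_s|<\ep'$ for some $b\in\cP_0$. We take $R$ so large that $N_b\le\ep'R^{1/2}$ for all $b\in\cP_0$. Only finitely many functions $f_{b,R}$ and $H_{b,R}$ are now involved, and $r_0$ and $C_0$ may depend on all of them.

Choose $b\in\cP_0$ corresponding to $a=a^r$, and write $f=f_{b,R}$ and $H=H_{b,R}$. By \eqref{eq:parametrix},
\begin{align*}
\ban{m,F^{[r]}}={}&\sum_s\ban{m\,\omega_s,(D_sf)^{[r]}}-\sum_s\ban{m(\omega_s-a^r_s),(D_sf)^{[r]}}\\
&-\sum_s(a_s^r-b_s)\ban{m,(D_sf)^{[r]}}-R^{-1}\ban{m,H^{[Rr]}},
\end{align*}
where $a^r_s$ is held fixed in the sum over $\Gamma$.

We estimate the absolute values of the four terms. The first is at most $C_0\theta_r(m_r+1)$, by \eqref{eq:consistency} and \eqref{eq:weak}. The second is at most $C_0A_r$, by Lemma~\ref{l:transfer}. For the last two we use \eqref{eq:nonzero}, \eqref{eq:Riemann} and Lemma~\ref{l:transfer}. They are at most
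\[
C\ep'O_r+C_0\,\frac{m_r}r\qquad\text{and}\qquad C\ep'R^{-1/2}O_{Rr}+C_0\,\frac{m_{Rr}}r.
\]
Since $m_{Rr}\le CRm_r$, the lemma follows by choosing $\ep'=\ep/C$.
\end{proof}

\subsection{Reduction to finitely many test functions}

Next we split a general test function into a distant part, a rapidly varying part and a part that lies in a fixed finite dimensional space.

\begin{lemma}\label{l:reduce}
Let $K\in\D$ with $K\ge32$. There are finitely many functions $F_i\in C_c^\infty(\G)$, $i\in I$, with zero integral, and numbers $r_1$ and $C_1$, all depending on $K$, such that for $r\ge r_1$
\[
O_r\le U_r+C\sum_{i\in I}|\ban{m,F_i^{[r]}}|+C_1\frac{m_r}r.
\]
Here $U_r$ is a nonnegative random variable with
\[
\E[U_r^2/m_r]\le\frac CK\big(\cO(Kr)+\cO(r/K)\big),
\]
and $C$ does not depend on $K$.
\end{lemma}

\begin{proof}
Let $g$ have zero sum and $\|g\|_r\le1$.

\emph{Step 1: the distant part.} Set
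\[
\vartheta(z)=\min\big\{1,(2-|z|/(Kr))^+\big\},\qquad \hat\vartheta=\vartheta\Big/\sum_z\vartheta(z).
\]
By \eqref{eq:scales} and Remark~\ref{r:norm}(b),
\[
\|(1-\vartheta)g\|_{Kr}\le C/K,\quad \|\vartheta g\|_r\le C,\quad \|\hat\vartheta\|_{Kr}\le C,\quad \|\hat\vartheta\|_r\le CK.
\]
In particular, $\sigma=\sum_z(1-\vartheta(z))g(z)$ satisfies $|\sigma|\le C/K$. The function $g'=\vartheta g+\sigma\hat\vartheta$ has zero sum and vanishes outside $B(e,2Kr)$. Moreover,
\begin{equation}\label{eq:far}
\|g'\|_r\le C,\qquad |\ban{m,g-g'}|\le CK^{-1}O_{Kr}.
\end{equation}

\emph{Step 2: the rapidly varying part.} Take a maximal $1/K$-separated set in $\G$ for the distance $\|\xi^{-1}*\eta\|$. We center at each of its points a left translate of $\zeta\circ\delta_K$, where $\zeta\ge0$ is a cutoff as in the previous proof, and we divide by the sum. This gives a smooth partition of unity $(\chi_i)$. Each $\chi_i$ is $CK$-Lipschitz, is supported in a ball of radius $2/K$, and has $\int\chi_i\approx K^{-Q}$. Let $I$ be the finite set of indices for which the support of $\chi_i$ meets $\{\|\xi\|\le2K\}$.

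Set $q=r/K$ and $\tilde\chi_i(z)=\chi_i(\delta_{1/r}\bar z)$. Let $r$ be large, depending on $K$. For $i\in I$, the support of $\tilde\chi_i$ then has diameter at most $5q$, because $*_{1/r}$ converges to $*$ locally uniformly. By \eqref{eq:Riemann} and the comparison \eqref{eq:products},
\[
\sum_z\tilde\chi_i(z)\approx q^Q,\qquad |\tilde\chi_i(z)-\tilde\chi_i(z')|\le C\big(d(z,z')/q\big)^{1/2}.
\]
We fix a point $y_i$ in the support of $\tilde\chi_i$ and put $p_i=q^Q\phi_r(y_i)$. These choices depend neither on $g$ nor on $\omega$. By \eqref{eq:lip}, \eqref{eq:doubling} and \eqref{eq:conv},
\begin{equation}\label{eq:weights}
\sum_{i\in I}p_i\le C,\qquad \sum_{i\in I}p_i\,m_q(y_i)\le C\sum_z\phi_r(z)m_q(z)\le Cm_r.
\end{equation}

Let $c_i$ be the average of $g'$ with the weight $\tilde\chi_i$, and let $g_i=\tilde\chi_i(g'-c_i)$. Then
\[
g'=\sum_{i\in I}g_i+\sum_{i\in I}c_i\tilde\chi_i,
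\]
and each $g_i$ has zero sum. On the support of $\tilde\chi_i$, translated by $y_i^{-1}$, Remark~\ref{r:norm}(c) applies at scale $q$ to $g'-c_i$, with $M=CK^{-1/2}\phi_r(y_i)$. It gives $\|g_i(y_i\,\cdot)\|_q\le CK^{-1/2}p_i$, and hence
\begin{equation}\label{eq:fine}
|\ban{m,g_i}|\le CK^{-1/2}p_i\,O_q(y_i).
\end{equation}

\emph{Step 3: the remaining part.} The numbers $\gamma_i=r^Qc_i$ satisfy $|\gamma_i|\le C$, and $\sum_ic_i\tilde\chi_i=\sum_i\gamma_i\chi_i^{[r]}$ has zero sum. By \eqref{eq:Riemann}, we get $|\sum_i\gamma_i\int\chi_i|\le C_1/r$. Fix $\psi\in C_c^\infty(\G)$ with $\int\psi=1$, and put $F_i=\chi_i-(\int\chi_i)\psi$. Then, after increasing $C_1$,
\begin{equation}\label{eq:smooth}
\Big|\Big\langle m,\sum_ic_i\tilde\chi_i\Big\rangle\Big|\le C\sum_i|\ban{m,F_i^{[r]}}|+C_1\frac{m_r}r.
\end{equation}

Adding \eqref{eq:far}, \eqref{eq:fine} and \eqref{eq:smooth}, we obtain the bound for $O_r$ with
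\[
U_r=CK^{-1}O_{Kr}+CK^{-1/2}\sum_ip_iO_q(y_i).
\]
We have $m_{Kr}\le CKm_r$. Together with the Cauchy--Schwarz inequality and \eqref{eq:weights}, this gives
\[
\frac{U_r^2}{m_r}\le\frac CK\,\frac{O_{Kr}^2}{m_{Kr}}+\frac CK\sum_ip_i\frac{O_q(y_i)^2}{m_q(y_i)}.
\]
It remains to take expectations and to use stationarity.
\end{proof}

\subsection{The entropy bound}

The two lemmas and the square function estimate now combine into a bound that is uniform in $\lambda$.

\begin{theorem}\label{t:entropy}
We have $\E[m^\lambda\log m^\lambda]\le C$ for all $0<\lambda\le1/2$.
\end{theorem}

\begin{proof}
Let $K$ be as in Lemma~\ref{l:reduce}. We apply Lemma~\ref{l:freeze} to each $F_i$, with $\ep=1/(K\,\#I)$ and a common $R\in\D$. We find $r_2\in\D$ with $r_2\ge K$ and a number $C_2$, both depending on $K$, such that $O_r\le V_r+W_r$ for $r\ge r_2$, where
\[
V_r=U_r+\frac CK\big(O_r+R^{-1/2}O_{Rr}\big)+C_2A_r,\qquad W_r=C_2\,\theta_r(m_r+1).
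\]
Since also $O_r\le m_r$, we have $O_r\le V_r+\min\{W_r,m_r\}$. Therefore
\[
O_r^2/m_r\le2V_r^2/m_r+2W_r.
\]
We take expectations and use $m_{Rr}\le CRm_r$. This gives
\[
\cO(r)\le\frac CK\big(\cO(Kr)+\cO(r/K)+\cO(r)+\cO(Rr)\big)+C_3\big(\cA(r)+\theta_r\big),
\]
where $C$ is independent of $K$ and $C_3$ may depend on it. We now fix $K$ so that $C/K\le1/8$.

For $T\in\D$, let $\Sigma_T$ be the sum of $\cO(r)$ over $r\in\D$ with $r\le T$. We sum the last inequality over $r_2\le r\le T$, and we use $\cO\le1$ for the scales below $r_2$ and above $T$. We get
\[
\Sigma_T\le\log_2r_2+\frac18\big(4\Sigma_T+\log_2K+\log_2R\big)+C_3\sum_{r\in\D}\big(\cA(r)+\theta_r\big).
\]
By Proposition~\ref{p:square}, $\Sigma_T$ is bounded independently of $T$, $\lambda$ and $\PP$. Proposition~\ref{p:entropy} concludes the proof.
\end{proof}

What remains is the standard argument of \cite{PV,Koz}.

\begin{proof}[Proof of Theorem~\ref{t:measure}]
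By Theorem~\ref{t:entropy}, the densities $m^\lambda$ are uniformly integrable. Along a sequence $\lambda\to0$ they converge weakly in $L^1(\PP)$ to a probability density $\rho$. The entropy is weakly lower semicontinuous, so \eqref{eq:mainentropy} holds. The operator $\Pi^*$ is bounded on $L^1(\PP)$, so \eqref{eq:resolvent} gives $\Pi^*\rho=\rho$. Hence $\QQ=\rho\,\PP$ is invariant.

The equation $\Pi^*\rho=\rho$ implies that $\rho\ge\kappa\,\rho\circ\tau_{s^{-1}}$ for all $s\in S$. Since the shifts preserve $\PP$, the set $\{\rho=0\}$ is invariant under each $\tau_s$, up to null sets. As $S$ generates $\Gamma$ and $\PP$ is ergodic, $\rho>0$ almost surely.

Similarly, if $\Pi1_B=1_B$ almost surely, then $1_B\le1_B\circ\tau_s$ for all $s\in S$. So $B$ is invariant under the shifts, and $\PP(B)\in\{0,1\}$. Thus $\QQ$ is ergodic. These arguments apply to every absolutely continuous invariant probability measure. Two equivalent ergodic measures coincide, and uniqueness follows.
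\end{proof}

\section{The invariance principle}

We now deduce the scaling limit from Theorem~\ref{t:measure}. We use the diffusion approximation theorem \cite[Chapter 7, Theorem 4.1]{EK} in the following form.

Let $b$ and $c$ be continuous drift and diffusion coefficients on a Euclidean space, for which the martingale problem is well posed. Let $(W^n_k)_{k\ge0}$ be processes starting at $0$. Given $M,T>0$, let $\sigma_n$ be the minimum of $\lceil nT\rceil$ and of the first $k$ at which the Euclidean norm of $W_k^n$ is at least $M$. Suppose that, for all $M$ and $T$,
\begin{enumerate}[(i)]
\item the increments $W^n_{k+1}-W^n_k$ with $k<\sigma_n$ tend to zero uniformly;
\item the sums over $k<l$ of their conditional means and covariances differ from $\frac1n\sum_{k<l}b(W_k^n)$ and $\frac1n\sum_{k<l}c(W_k^n)$ by quantities that tend to zero in probability, uniformly in $l\le\sigma_n$.
\end{enumerate}
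Then $(W^n_{\lfloor nt\rfloor})_{t\ge0}$ converges in law to the diffusion with coefficients $b$ and $c$.

\begin{proof}[Proof of Theorem~\ref{t:QIP}]
By Theorem~\ref{t:measure} and Birkhoff's theorem, for $\PP$-a.e.\ $\omega$ we have
\begin{equation}\label{eq:LLN}
\frac1n\sum_{k<n}\omega_s(Y_k)\to\bar a_s\qquad P_\omega\text{-a.s., for all }s\in S.
\end{equation}
We fix such an $\omega$ and put $W_k^n=\delta_{1/\sqrt n}\overline{Y_k}$.

Let $\mathrm{id}$ be the identity map of the vector space $\fn$, and consider the polynomial maps $b_s=D_s\mathrm{id}$ and $c_s=X_s\mathrm{id}\otimes X_s\mathrm{id}$. The coefficients of $\cL_{\bar a}$ are $b=\sum_s\bar a_sb_s$ and $c=\sum_s\bar a_sc_s$. The associated stochastic differential equation is triangular: the coefficients of the component in $V_j$ depend only on the components of lower weight. It therefore has a unique global solution, and the martingale problem is well posed.

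By Lemma~\ref{l:Taylor}, for $k<\sigma_n$ the increment $W^n_{k+1}-W^n_k$ is $O(n^{-1/2})$, which gives (i). Up to errors $O(n^{-3/2})$, its conditional mean and covariance are
\[
\frac1n\sum_s\omega_s(Y_k)\,b_s(W_k^n)\qquad\text{and}\qquad\frac1n\sum_s\omega_s(Y_k)\,c_s(W^n_k).
\]
So (ii) follows if we show that, for every polynomial $\Phi$ and every $s\in S$,
\begin{equation}\label{eq:averaging}
\max_{l\le\sigma_n}\Big|\frac1n\sum_{k<l}\big(\omega_s(Y_k)-\bar a_s\big)\Phi(W^n_k)\Big|\to0\quad\text{in probability.}
\end{equation}

Fix $0<\theta<1$ and divide time into blocks of length $\lceil\theta n\rceil$. The conditional means and covariances above are $O(1/n)$. Hence, for large $n$ and for $k,k'$ in the same block,
\[
E_\omega|W^n_{k\wedge\sigma_n}-W^n_{k'\wedge\sigma_n}|^2\le C_M\,\theta.
\]
In \eqref{eq:averaging} we replace $\Phi(W_k^n)$ by its value at the start of the block. This changes the maximum by a quantity whose expectation is at most $C_{M,T,\Phi}\sqrt\theta$. After the replacement, the last incomplete block contributes at most $C_{M,\Phi}\,\theta$. The number of complete blocks is bounded independently of $n$, and the contribution of each tends to zero almost surely, by \eqref{eq:LLN}. Letting $n\to\infty$ and then $\theta\to0$, we obtain \eqref{eq:averaging}. This proves the first statement.

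Apart from \eqref{eq:LLN}, we have used only Lemma~\ref{l:Taylor}, whose proof requires only that $\sum_sa_s\bar s\in\fn^2$ for $a\in\cP$. The corresponding property holds for the steps $(\bar s,1)$ and the filtration of $\fn\oplus\R$ defined by $(v,1)$. So the same proof applies to the space-time walk. The first layer of its limit group is identified with $\fn/[\fn,\fn]$ by the map $(\xi,t)\mapsto\xi-t\tilde v$ modulo $[\fn,\fn]$. Projecting onto this layer gives the last statement.
\end{proof}

\begin{remark}
Suppose that $S=S^{-1}$ and $\omega_s=\omega_{s^{-1}}$ almost surely. Then $v=0$ and $\sum_s\bar a_sZ_s=0$, so the limit is a horizontal Brownian motion on the Carnot group of $\Gamma$. For a balanced environment without this symmetry, a drift in the second layer may remain, as it does in the periodic case \cite{IKN}.
\end{remark}

\section{Applications to time-dependent and periodic environments}

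We close with three consequences of the main theorems. The first two use a nonzero drift and a set of steps that is not symmetric.

\begin{example}[Time-dependent environments]
Suppose that $e\in S$, and let $\omega_s(x,k)$ be a uniformly elliptic balanced environment on $\Gamma$ that also depends on the time $k\in\Z$. We assume that its law is invariant and ergodic under $\Gamma\times\Z$. The set $S\times\{1\}$ generates $\Gamma\times\Z$, and $(Y_n,n)$ is a walk with constant drift $(0,1)$. The limit group is the product of the Carnot group of $\Gamma$ with $\R$. By Theorem~\ref{t:QIP}, the quenched invariance principle holds for $(Y_n)$, with the same scaling as in a static environment. For $\Gamma=\Z^d$, compare \cite{DGR}.
\end{example}

\begin{example}[Random acceleration]
Let $\Gamma=\Z^d\times\Z^d\times\Z$ be the discrete Galilean group, with product
\[
(x,p,k)(x',p',k')=(x+x'+k'p,\ p+p',\ k+k').
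\]
It is nilpotent of step two, and it is generated by the steps $(0,\sigma,1)$ with $\sigma\in\{0,\pm e_1,\dots,\pm e_d\}$. The walk describes a particle with position $x_n$ and velocity $p_n$, where
\[
x_{n+1}=x_n+p_n,\qquad p_{n+1}=p_n+\sigma\quad\text{with probability }\omega_\sigma(x_n,p_n,n).
\]
Assume that $\omega_\sigma\ge\kappa$, that $\sum_\sigma\omega_\sigma\,\sigma=0$, and that the law of $\omega$ is invariant and ergodic under $\Gamma$. Then the drift is constant. By the last statement of Theorem~\ref{t:QIP} and the identity $x_n=\sum_{k<n}p_k$, for almost every environment
\[
\big(n^{-3/2}x_{\lfloor nt\rfloor},\ n^{-1/2}p_{\lfloor nt\rfloor}\big)\ \Longrightarrow\ \Big(\int_0^tB_u\,du,\ B_t\Big).
\]
Here $B$ is a Brownian motion with a deterministic nondegenerate covariance, so the limit is a Kolmogorov diffusion.
\end{example}

Finally, the constant in \eqref{eq:mainentropy} does not depend on $\PP$. This gives a deterministic estimate that is uniform over all finite quotients of $\Gamma$.

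\begin{corollary}
Let $\Lambda\subset\Gamma$ be a subgroup of finite index $N$, and let $\omega\in\Omega$ be invariant under $\Lambda$. Then the stationary distribution $\nu$ of the induced walk on $\Lambda\backslash\Gamma$ satisfies
\[
-\sum_x\nu(x)\log\nu(x)\ge\log N-C,
\]
where $C$ depends neither on $\Lambda$ nor on $\omega$.
\end{corollary}

\begin{proof}
The induced walk is irreducible, because $S$ generates $\Gamma$ and the quotient is finite. Let $\PP$ be the law of $\tau_x\omega$, where $\Lambda x$ is uniformly distributed. This law is invariant and ergodic. With $\rho$ as in Theorem~\ref{t:measure}, the equation $\Pi^*\rho=\rho$ says that $\Lambda x\mapsto\rho(\tau_x\omega)/N$ is a stationary distribution. It therefore equals $\nu$, and the claim is \eqref{eq:mainentropy}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGT} F. Abedin, C. E. Guti\'errez, G. Tralli, \emph{Harnack's inequality for a class of non-divergent equations in the Heisenberg group}, arXiv:1705.10856.

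\bibitem{Ale} G. K. Alexopoulos, \emph{Random walks on discrete groups of polynomial volume growth}, Ann. Probab. 30 (2002), 723--801.

\bibitem{ADHRS} A. Arroyo-Rabasa, G. De Philippis, J. Hirsch, F. Rindler, A. Skorobogatova, \emph{Higher integrability for measures satisfying a PDE constraint}, arXiv:2106.03077.

\bibitem{BB} T. B\'enard, E. Breuillard, \emph{The central limit theorem on nilpotent Lie groups}, arXiv:2302.06024.

\bibitem{BD} N. Berger, J.-D. Deuschel, \emph{A quenched invariance principle for non-elliptic random walk in i.i.d.\ balanced random environment}, Probab. Theory Related Fields 158 (2014), 91--126.

\bibitem{CR} P. Cr\'epel, A. Raugi, \emph{Th\'eor\`eme central limite sur les groupes nilpotents}, Ann. Inst. H. Poincar\'e Sect. B 14 (1978), 145--164.

\bibitem{DGMV} G. De Philippis, A. Gervani, A. Massaccesi, D. Vittone, \emph{$\mathcal A$-free measures and the Rank-one Theorem in Carnot groups}, arXiv:2609.25895.

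\bibitem{DR} G. De Philippis, F. Rindler, \emph{On the structure of $\mathcal A$-free measures and applications}, Ann. of Math. 184 (2016), 1017--1039.

\bibitem{DGR} J.-D. Deuschel, X. Guo, A. F. Ram\'irez, \emph{Quenched invariance principle for random walk in time-dependent balanced random environment}, arXiv:1503.01964.

\bibitem{EK} S. N. Ethier, T. G. Kurtz, \emph{Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FKP} R. A. Fefferman, C. E. Kenig, J. Pipher, \emph{The theory of weights and the Dirichlet problem for elliptic equations}, Ann. of Math. 134 (1991), 65--124.

\bibitem{Fol} G. B. Folland, \emph{Subelliptic estimates and function spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975), 161--207.

\bibitem{Gui} Y. Guivarc'h, \emph{Croissance polynomiale et p\'eriodes des fonctions harmoniques}, Bull. Soc. Math. France 101 (1973), 333--379.

\bibitem{GZ} X. Guo, O. Zeitouni, \emph{Quenched invariance principle for random walks in balanced random environment}, Probab. Theory Related Fields 152 (2012), 207--230.

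\bibitem{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. 119 (1967), 147--171.

\bibitem{IKN} S. Ishiwata, H. Kawabi, R. Namba, \emph{Central limit theorems for non-symmetric random walks on nilpotent covering graphs: Part I}, arXiv:1806.03804.

\bibitem{Koz} S. M. Kozlov, \emph{The method of averaging and walks in inhomogeneous environments}, Russian Math. Surveys 40 (1985), 73--145.

\bibitem{KT} H.-J. Kuo, N. S. Trudinger, \emph{Linear elliptic difference inequalities with random coefficients}, Math. Comp. 55 (1990), 37--53.

\bibitem{Law} G. F. Lawler, \emph{Weak convergence of a random walk in a random environment}, Comm. Math. Phys. 87 (1982), 81--87.

\bibitem{LMM} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre, Y. Zhu, \emph{An Aleksandrov estimate for kinetic equations with rough coefficients}, arXiv:2610.13921.

\bibitem{PV} G. C. Papanicolaou, S. R. S. Varadhan, \emph{Diffusions with random coefficients}, in: Statistics and Probability: Essays in Honor of C. R. Rao, North-Holland, 1982, 547--552.

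\bibitem{Rag} M. S. Raghunathan, \emph{Discrete Subgroups of Lie Groups}, Springer, 1972.

\bibitem{Ste} E. M. Stein, \emph{Harmonic Analysis}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
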